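\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BF}{\mathbb F}
\newcommand{\calA}{\mathcal A}
\newcommand{\Afr}{\mathcal A^{\mathrm{fr}}}
\newcommand{\Qfr}{Q^{\mathrm{fr}}}
\newcommand{\calK}{\mathcal K}
\newcommand{\hK}{\widehat{\mathcal K}}
\newcommand{\calR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\fk}{\mathfrak k}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[Torsion and the collapse of the Vassiliev spectral sequence]
{Torsion and the collapse of the Vassiliev spectral sequence for classical knots}
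\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, for every prime $p$, that the Vassiliev spectral sequence for long
knots in $\BR^3$ collapses modulo $p$ along its main diagonal if and only if
the algebra of chord diagrams has no $p$-torsion. Over the integers, $\tau$
independent $p$-torsion generators force at least $\tau-1$ relations among chord
diagrams beyond the one-term and four-term relations. As a corollary, collapse
at any one odd prime would imply that rational Vassiliev invariants detect the
orientation of knots.

The proof turns each torsion class into a multiplicative relation among knots
and tests these relations with a valuation on a Rees algebra. The corollary also
uses a Lie algebra of divergence-free vector fields in characteristic $p$.
We do not decide whether the torsion exists.
\end{abstract}

\maketitle

\section{Introduction}

Let $\calK$ be the free abelian group on isotopy classes of long knots in
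$\BR^3$, or equivalently of oriented knots in $S^3$. Connected sum makes it a
commutative ring. A singular knot with $n$ double points defines an element of
$\calK$, the alternating sum of its resolutions, and these elements span the
$n$th term $\calK_n$ of the \emph{Vassiliev filtration}. Let
$\calA=\bigoplus\calA_n$ be the ring of integral chord diagrams modulo the
one-term and four-term relations. There is a surjection of graded rings
$$
\phi\colon\calA\longrightarrow\gr\calK=\bigoplus_n\calK_n/\calK_{n+1}.
$$
A \emph{weight system} of degree $n$ with values in an abelian group $M$ is a
homomorphism $\calA_n\to M$. It is \emph{integrable} if it has the form
$v\circ\phi$ for a homomorphism $v\colon\calK/\calK_{n+1}\to M$, that is, for a
Vassiliev invariant of order at most $n$.

Weight systems form the main diagonal of the first page of Vassiliev's spectral
sequence, and the integrable ones are those that survive \cite{Vas,BL}. So on
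this diagonal Vassiliev's collapse conjecture says that every weight system is
integrable. Kontsevich proved this for $M=\BQ$ \cite{Kon,BN}, which amounts to
saying that $\ker\phi$ is a torsion group. Lambrechts, Turchin and Voli\'c proved
rational collapse in all degrees for long knots in $\BR^d$ with $d\geq4$
\cite{LTV}. They asked what happens for $d=3$ and what happens over the integers.

For the related spectral sequences of embedding calculus, Boavida de Brito and
Horel showed that short differentials vanish at a prime $p$ \cite{BH}. Marino and
Salvatore found a differential modulo $2$, away from the main diagonal
\cite{MS}. On the diagonal, Ohtsuki's problem list records the conjecture that
chord diagrams have no torsion, and Lin's conjecture that weight systems with
arbitrary coefficients are integrable \cite[Conjectures 2.2 and 2.3]{Oh}; see
also \cite{BS}. The first implies the second by Kontsevich's theorem. Stanford
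found by computer that a particular $2$-torsion diagram on two strands obstructs
integration for string links \cite{Sta}.

Our first result is that for knots \emph{every} torsion class is an obstruction.
The two conjectures are therefore equivalent, one prime at a time.

\begin{thm}\label{T:modp}
For a prime $p$, the following are equivalent.
\begin{enumerate}
\item[(i)] Every weight system with values in $\BF_p$ is integrable.
\item[(ii)] The group $\calA$ has no element of order $p$.
\item[(iii)] Every weight system with values in a $\BZ_{(p)}$-module is integrable.
\end{enumerate}
\end{thm}

A weight system with values in $\BF_p$ might fail to be integrable and yet
become integrable once $\BF_p$ is embedded in $\BQ/\BZ$. This is impossible
exactly when it is nonzero on $\ker\phi$, and the second result measures that
kernel. Let $Q=\calA_+/\calA_+^2$ be the group of indecomposables. Let $\tau_p$,
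possibly infinite, be the number of cyclic summands of $p$-power order in $Q$.
Let $\fk_p$ be the image of $\ker\phi$ in $\calA\otimes\BF_p$.

\begin{thm}\label{T:integral}
The ideal $\fk_p$ cannot be generated by fewer than $\tau_p-1$ elements. If
$\tau_p\geq2$, then it is nonzero in all sufficiently large degrees.
\end{thm}

The mechanism is already visible in a group ring. If $g^p=h^p=1$, then $x=g-1$
and $y=h-1$ satisfy $px=-x^p$ and $py=-y^p$ up to terms that can be pushed into
higher filtration. Computing $pxy$ in two ways gives $x^py=xy^p$ in the
associated graded ring. This relation is classical \cite[Chapter VIII]{Pas}, and
it does not hold in the symmetric algebra on the group.

Since $\calK$ is a monoid ring and $\calA$ is a symmetric algebra, one expects the
same discrepancy for knots. The difficulty is that a torsion diagram need not
lift to a torsion knot. It only lifts to a knot some power of which is an unknown
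infinite product of knots of higher order. We show that the unknown product does
not matter. If $\phi$ had too small a kernel, the generators of $\calK$ would
have nearly algebraically independent leading terms for a suitable valuation.
Such elements satisfy too few multiplicative relations.

\vskip 6pt
\noindent
These results connect the collapse problem with a second old question. The
\emph{odd Vassiliev conjecture} asserts that no rational Vassiliev invariant
distinguishes a knot from its reverse. It is known through order $12$
\cite{Kne}, and for diagrams with at most four loops \cite{MO,Kup}.

\begin{thm}\label{T:dichotomy}
At least one of the following holds.
\begin{enumerate}
\item[(A)] Some rational Vassiliev invariant distinguishes a knot from its reverse.
\item[(B)] For every odd prime $p$, the ideal $\fk_p$ is not finitely generated.
In every sufficiently large degree there is a weight system with values in
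$\BF_p$ that is not integrable in any abelian group containing $\BF_p$.
\end{enumerate}
\end{thm}

Thus the odd Vassiliev conjecture is incompatible with Vassiliev's collapse
conjecture over $\BZ[1/N]$, however large $N$ is.

These theorems fall short of settling the collapse conjecture. They reduce its
main diagonal to a question about chord diagrams, but we do not prove that torsion
exists, and we do not decide between (A) and (B). We say nothing about $d\geq4$.
The argument relies on products of diagrams, so it also leaves open the
corresponding question for additive invariants \cite{Hab}.

\subsection{Organization of the paper}
Section~\ref{S:diagrams} recalls the structure of $\calA$ over the integers. In
Section~\ref{S:group} we associate a multiplicative relation among knots to each
torsion generator, and in Section~\ref{S:valuation} we bound the number of such
relations. Section~\ref{S:lie} constructs diagrams that differ from their
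reverses modulo $p$. The three theorems are proved in Section~\ref{S:proofs}.

\section{Chord diagrams over the integers}\label{S:diagrams}

In this section we recall that $\calA$ is a symmetric algebra without any
denominators being inverted. The result and the projection $\pi$ below are due to
Lando \cite{Lan}. We include a proof because we need the formulas.

Chord diagrams are drawn on an oriented line. Let $\Afr$ be the group they span
modulo the four-term relation. It is a commutative ring under concatenation
\cite{BN}, and $\calA=\Afr/(\theta)$, where $\theta$ is the diagram with one
chord. Put $\Qfr=\Afr_+/(\Afr_+)^2$, so that $\Qfr=\BZ\theta\oplus Q$.

If $J$ is a set of chords of $D$, let $D_J$ be the diagram formed by those chords.
Summing over unordered partitions of the chords into nonempty blocks
$J_1,\dots,J_k$, define
\begin{align*}
\pi(D)&=\sum(-1)^{k-1}(k-1)!\,D_{J_1}\cdots D_{J_k}\ \in\ \Afr_+,\\
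E(D)&=\sum[D_{J_1}]\cdots[D_{J_k}]\ \in\ \Sym(\Qfr).
\end{align*}
Both maps respect the four-term relation. If the two chords involved in the
relation lie in one block, the relation holds in that block. Otherwise its four
terms cancel in pairs.

\begin{prop}\label{P:lando}
The map $\pi$ factors through $\Qfr$. It induces isomorphisms of rings
$\Sym(\Qfr)\cong\Afr$ and $\Sym(Q)\cong\calA$.
\end{prop}

\begin{proof}
Introduce a variable $s_b$ with $s_b^2=0$ for each chord $b$. Then $\pi(D)$ is the
coefficient of $\prod_bs_b$ in the formal logarithm of
$\sum_JD_J\prod_{b\in J}s_b$. If $D$ is a concatenation of two nonempty diagrams,
this series is a product of two series in disjoint sets of variables, and the
coefficient vanishes. This is an identity of integer polynomials in the
subdiagrams of the two factors, so it is valid in $\Afr$. Hence $\pi$ kills
products.

Since $\pi(D)\equiv D$ modulo products, the induced ring map
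$\Sym(\Qfr)\to\Afr$ is onto. The map $E$ is a ring homomorphism, because a block
that meets both factors of a concatenation gives zero in $\Qfr$. Also
$E\pi(D)\equiv[D]$ modulo $\Sym^{\geq2}(\Qfr)$. The composite
$\Sym(\Qfr)\to\Afr\to\Sym(\Qfr)$ is therefore unipotent in each degree, and the
first map is injective. Dividing by $\theta=\pi(\theta)$ gives the statement for
$\calA$.
\end{proof}

Fix a prime $p$. Write each $Q_m$ as a direct sum of cyclic groups of infinite or
prime power order, and discard the summands of finite order prime to $p$. Let
$\eta_i$, $i\in I$, be generators of the remaining summands, and let $m_i$ be the
degree of $\eta_i$. We call $a\in I$ a \emph{torsion index} if $\eta_a$ has finite
order, and denote this order by $q_a$. There are $\tau_p$ torsion indices. With
$y_i=\pi(\eta_i)$, Proposition~\ref{P:lando} gives
\begin{equation}\label{E:poly}
\calA\otimes\BF_p=\BF_p[y_i:i\in I],\qquad\deg y_i=m_i.
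\end{equation}
It also shows that $\calA$ has $p$-torsion if and only if $\tau_p>0$.

\section{Multiplicative relations among knots}\label{S:group}

Here we lift the generators $y_i$ to quotients of knots and show that each
torsion index gives a relation among these lifts. The filtered group of knots
goes back to Goussarov \cite{Gus} and was studied further by Habiro \cite{Hab}.
We need only its elementary properties.

Let $\hK=\varprojlim(\calK/\calK_n)\otimes\BZ_p$, with its induced filtration
$\hK_n$. Its associated graded ring is $\gr\calK\otimes\BZ_p$. The \emph{symbol}
of an element of $\hK_n$ is its class modulo $\hK_{n+1}$. The multiplicative group
$1+\hK_1$ is a $\BZ_p$-module, with
$$(1+x)^c=\sum_{n\geq0}\binom cnx^n,$$
and each $1+\hK_n$ is a submodule.

Let $G$ be the Grothendieck group of the monoid of knots, written
multiplicatively. Every knot can be unknotted by crossing changes, so it lies in
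$1+\calK_1$. We thus have homomorphisms
$$
\iota\colon G\to1+\hK_1,\qquad
\lambda\colon\calK\to G,\quad\lambda\Big(\sum n_KK\Big)=\prod K^{n_K}.
$$
Put $G_m=\lambda(\calK_m)$. The map $\lambda$ kills $(K-1)(K'-1)$, hence all of
$\calK_1^2$. So $\lambda\phi$ induces a surjection
\begin{equation}\label{E:QG}
Q_m\longrightarrow G_m/G_{m+1}.
\end{equation}

\begin{lemma}\label{L:log}
Let $L\in\calK_m$ be a singular knot with $m\geq1$ double points and chord
diagram $D$. Then $\iota\lambda(L)-1$ lies in $\hK_m$ and has symbol $\phi\pi(D)$.
\end{lemma}

\begin{proof}
Let $B$ be the set of double points. For $S\subset B$, let $L_S$ be the resolution
that is positive on $S$ and negative elsewhere. For $J\subset B$ put
$$t_J=L_\emptyset^{-1}\sum_{S\subset J}(-1)^{|J|-|S|}L_S.$$
The sum is a singular knot with double points $J$, so $t_J$ lies in $\hK_{|J|}$
and has symbol $\phi(D_J)$. By M\"obius inversion,
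$$
\iota\lambda(L)=\prod_{S\subset B}
\Big(1+\sum_{\emptyset\neq J\subset S}t_J\Big)^{(-1)^{m-|S|}}.
$$

Regard the right side as an integer power series $\Phi$ in indeterminates $t_J$ of
weight $|J|$. Fix $b\in B$ and set $t_J=0$ whenever $b\in J$. The factors for $S$
and $S\cup\{b\}$ then cancel, and $\Phi$ becomes $1$. So in each nonconstant
monomial of $\Phi$ the sets $J$ cover $B$. Such a monomial has weight at least
$m$, with equality only if the sets form a partition $J_1,\dots,J_k$.

Since $(\Phi-1)^2$ has weight at least $2m$, a partition monomial has the same
coefficient in $\Phi$ as in $\log\Phi$. Only the factor $S=B$ contributes to the
latter, and it gives $(-1)^{k-1}(k-1)!$.
\end{proof}

It follows that $\iota(G_m)\subset1+\hK_m$. Lift each $\eta_i$ to a combination of
singular knots with $m_i$ double points, and apply $\iota\lambda$. We obtain
elements
$$
g_i\in1+\hK_{m_i}\quad\text{such that $g_i-1$ has symbol $\phi(y_i)$.}
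$$
There are finitely many indices of each degree, so $\prod_ig_i^{c_i}$ converges
for every vector $c\in\BZ_p^I$. The vectors for which this product equals $1$
form a $\BZ_p$-submodule $\mathrm{Rel}\subset\BZ_p^I$.

\begin{prop}\label{P:relations}
For each torsion index $a$ there are $c_{ai}\in\BZ_p$ such that
\begin{equation}\label{E:relation}
g_a^{q_a}=\prod_{i\,:\,m_i>m_a}g_i^{c_{ai}}.
\end{equation}
Consequently $\mathrm{Rel}$ contains $\tau_p$ linearly independent vectors.
\end{prop}

\begin{proof}
Extend $\iota$ to $G\otimes\BZ_p$. Since $q_a\eta_a=0$, the left side of
\eqref{E:relation} lies in $\iota(G_{m_a+1}\otimes\BZ_p)$. By \eqref{E:QG}, every
element of $\iota(G_m\otimes\BZ_p)$ is a product of $p$-adic powers of the $g_i$
with $m_i=m$, times an element of $\iota(G_{m+1}\otimes\BZ_p)$. Iterating gives
\eqref{E:relation}.

Consider a nontrivial finite linear combination of the resulting vectors, and
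choose $a$ of least degree among the indices that occur. The $a$th coordinate of
the combination is a nonzero multiple of $q_a$. So the vectors are independent.
\end{proof}

\section{A valuation on the Rees algebra}\label{S:valuation}

In this section we bound the rank of $\mathrm{Rel}$ from above. By
\eqref{E:poly},
$$\gr\hK/p\gr\hK=\BF_p[y_i]/\fk_p.$$
Each generator of $\fk_p$ will leave room for one multiplicative relation. There
is room for one more, because the prime $p$ can itself contribute a
transcendental leading term.

\begin{prop}\label{P:rank}
If $\fk_p$ is generated by $h<\infty$ elements, then $\mathrm{Rel}$ has rank at
most $h+1$.
\end{prop}

\begin{proof}
The ideal $\fk_p$ is proper, and its generators involve finitely many variables.
In the polynomial ring on those variables, a minimal prime over the generators
has height at most $h$ by Krull's theorem \cite[Theorem 13.5]{Mat}. Extend this
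prime to a prime $\mathfrak P\supset\fk_p$ of $\BF_p[y_i:i\in I]$. There is then a
set $J\subset I$, with $|J|\leq h$, such that the $y_i$ with $i\notin J$ are
algebraically independent modulo $\mathfrak P$.

We first construct the valuation. Put $\hK_n=\hK$ for $n\leq0$ and form the Rees
algebra
$$
\calR=\bigoplus_{n\in\BZ}\hK_n\hbar^{-n}\subset\hK[\hbar,\hbar^{-1}].
$$
Then $\calR/(\hbar,p)=\BF_p[y_i]/\fk_p$, and $Y_i=(g_i-1)\hbar^{-m_i}$ maps to
$y_i$. Let $\mathfrak p\subset\calR$ be the preimage of $\mathfrak P$.

The element $\hbar$ is not a zero divisor, so it is not nilpotent in
$\calR_{\mathfrak p}$. Hence there is a prime $\mathfrak q\subset\mathfrak p$ with
$\hbar\notin\mathfrak q$. Let $F$ be the fraction field of $\calR/\mathfrak q$.
By \cite[Theorem 10.2]{Mat}, there is a valuation $v$ on $F$ that is nonnegative
on $\calR$ and positive exactly on $\mathfrak p$. In particular
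$$
0<v(\hbar)<\infty,\qquad v(p)>0,\qquad v(\hK_n)\geq n\,v(\hbar).
$$
The residue field of $v$ contains $\calR/\mathfrak p$. So the residues of the
$Y_i$ with $i\notin J$ are algebraically independent over $\BF_p$.

Next let $F_0\subset F$ be the subfield generated by $\hbar$ and the image of
$\BZ_p$. That image generates $\BF_p$ or $\BQ_p$, and in either case the residue
field is $\BF_p$. Adjoining one element raises the transcendence degree of the
residue field by at most one. So the residue field $\kappa_0$ of $F_0$ has
transcendence degree at most one over $\BF_p$.

By the exchange property we can enlarge $J$ to a set $J'$, with $|J'|\leq h+1$,
such that the residues of the $Y_i$ with $i\notin J'$ are algebraically
independent over $\kappa_0$. For a polynomial $P$ over $F_0$ in these variables,
it follows that
\begin{equation}\label{E:gauss}
v(P(Y))=\text{the least valuation of a coefficient of }P.
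\end{equation}

Now suppose that $\mathrm{Rel}$ has rank greater than $h+1$. It then contains a
nonzero vector $c$ that vanishes on $J'$. Choose $b$ with $c_b\neq0$, write
$c_b=p^ku$ with $u$ a unit, and put $N=p^km_b$. Expand the identity
$$\prod_{i\notin J'}(1+\hbar^{m_i}Y_i)^{c_i}=1$$
and collect the terms with $\hbar$-exponent between $1$ and $N$. They form a
polynomial
$$
P(Y)=\sum_{0<\sum n_im_i\leq N}\ \prod_i\binom{c_i}{n_i}\hbar^{n_im_i}Y_i^{n_i}
$$
whose value lies in $\hK_{N+1}$. Thus $v(P(Y))\geq(N+1)v(\hbar)$.

On the other hand, the coefficient of $Y_b^{p^k}$ in $P$ is
$\binom{c_b}{p^k}\hbar^N$, and this binomial coefficient is a $p$-adic unit. So
\eqref{E:gauss} gives $v(P(Y))\leq Nv(\hbar)$, a contradiction.
\end{proof}

\section{Divergence-free vector fields and the reversal of diagrams}\label{S:lie}

Let $r$ be the involution of $\Afr$ that reverses the line. It commutes with
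$\pi$, acts on $\calA$ and $Q$, and corresponds under $\phi$ to reversal of knots.
The aim of this section is the following statement.

\begin{prop}\label{P:odd}
Let $p$ be an odd prime. Then $r$ acts nontrivially on $Q_n\otimes\BF_p$ for
infinitely many $n$.
\end{prop}

We use the weight system of a finite-dimensional Lie algebra of divergence-free
vector fields in three variables. Its invariant form is the analog in
characteristic $p$ of Arnold's helicity \cite{Arn}. Invariant forms on such
algebras are known \cite{Far}, but we verify what we need.

\subsection{Connected Jacobi diagrams}
Let $\Gamma$ be a connected graph with $\ell\geq1$ linearly ordered univalent
vertices, called legs, and with cyclically oriented trivalent vertices. We recall
its expansion by the STU relation \cite{BN}.

Choose a spanning forest with one leg in each component, and cut the remaining
edges in half. Each leg is now the root of a Lie monomial in the half-edges.
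Expand the brackets as commutators, concatenate in the order of the legs, and
join the two halves of each cut edge by a chord. This gives an element
$C(\Gamma)\in\Afr$.

\begin{lemma}\label{L:connected}
We have $\pi(C(\Gamma))=C(\Gamma)$.
\end{lemma}

\begin{proof}
All terms of $C(\Gamma)$ have the same set of chords. Fix a partition of this set
into at least two blocks, and color each half-edge by its block. Since $\Gamma$ is
connected, some Lie monomial is not monochromatic. It therefore contains a bracket
whose two arguments are monochromatic and have different colors. Exchanging these
arguments changes the sign of a term but none of the diagrams $D_{J_i}$. So this
partition contributes zero to $\pi(C(\Gamma))$.
\end{proof}

Let $\mathfrak h$ be a finite-dimensional Lie algebra over a field, with a
nondegenerate invariant symmetric form. Placing the inverse of the form on each
chord gives a homomorphism $W\colon\Afr\to U(\mathfrak h)$ \cite{Kon,BN}.

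The element $W(C(\Gamma))$ lies in the $\ell$th term of the
Poincar\'e--Birkhoff--Witt filtration. Its leading term is a polynomial function
$\Gamma(\xi)$ of $\xi\in\mathfrak h$. This is computed by placing $\xi$ at each
leg, placing $\langle[\,\cdot\,,\cdot\,],\cdot\,\rangle$ at each trivalent vertex,
and contracting along the edges.

A chord diagram has an even number of endpoints, so $Wr=SW$, where $S$ is the
antipode. The antipode multiplies leading terms of degree $\ell$ by $(-1)^\ell$.
Hence, in odd characteristic,
\begin{equation}\label{E:test}
\ell\text{ odd and }\Gamma(\xi)\neq0\text{ for some }\xi
\quad\Longrightarrow\quad W\big(C(\Gamma)-rC(\Gamma)\big)\neq0.
\end{equation}

\subsection{The Lie algebra}
Let $q>18$ be a power of the odd prime $p$. Put $k=\BF_{q^3}$ and
$A=\BF_q^3\subset k^3$, and fix an isomorphism of additive groups
$x\colon A\to k$. For $a\in A$ and $X\in k^3$, write $X_a$ for a copy of $X$
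labeled by $a$. The formula
\begin{equation}\label{E:bracket}
[X_a,Y_b]=\big((X\cdot b)Y-(Y\cdot a)X\big)_{a+b}
\end{equation}
is a Lie bracket. It is the bracket of vector fields over the group algebra
$k[A]$, with respect to the three commuting derivations given by the coordinates.

Define the divergence of $Y_b$ to be $Y\cdot b$. If $X\cdot a=0$, then
\begin{equation}\label{E:div}
\operatorname{div}[X_a,Y_b]=(X\cdot b)\operatorname{div}Y_b.
\end{equation}
Put $\fg_a=\{X_a:X\cdot a=0\}$ for $a\neq0$. Since $[\fg_a,\fg_{-a}]=0$, the sum
$\fg=\bigoplus_{a\neq0}\fg_a$ is a subalgebra.

Pair $\fg_a$ with $\fg_{-a}$ by the rule
$$X\times Y=\langle X_a,Y_{-a}\rangle\,a,$$
and let all other pairs of summands be orthogonal. This form is symmetric and
nondegenerate. If $a+b+c=0$, then $[X_a,Y_b]=(c\times(X\times Y))_{-c}$, and so
$$\langle[X_a,Y_b],Z_c\rangle=\det(X,Y,Z).$$
The form is therefore invariant. The component of its inverse in
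$\fg_a\otimes\fg_{-a}$ is $X_a\otimes Y_{-a}-Y_a\otimes X_{-a}$, where
$X\times Y=a$. On the pair of covectors given by dot product with $\alpha$ and
$\beta$, it takes the value
\begin{equation}\label{E:propagator}
\det(a,\alpha,\beta).
\end{equation}

Multiplication by $x(a)$ on $\fg_a$ is a skew derivation $\partial$ of $\fg$. Let
$\hg=k\partial\oplus\fg\oplus kz$ be the corresponding double extension
\cite{MR}. Here $z$ is central, $[\partial,X]=\partial X$, and the bracket of
$X,Y\in\fg$ acquires the extra term $\langle\partial X,Y\rangle z$. The invariant
form extends, with $\partial$ and $z$ isotropic, orthogonal to $\fg$, and
satisfying $\langle\partial,z\rangle=1$.

\subsection{Evaluation on a prism}

\begin{proof}[Proof of Proposition~\ref{P:odd}]
Consider the graph formed by two triangles joined by three rungs. Orient its nine
edges, and attach $n_e$ legs along each edge $e$. The resulting graph $\Gamma$ has
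$\ell=\sum n_e$ legs, and $C(\Gamma)$ has degree $\ell+3$.

We compute $\Gamma(\partial)$ for $\mathfrak h=\hg$. The terms
$\partial\otimes z$ and $z\otimes\partial$ of the inverse form contribute nothing
on an internal edge, since $z$ is central. Each leg acts on its edge by
$\pm\partial$. Hence
\begin{equation}\label{E:sum}
\Gamma(\partial)=\pm\sum_uw(u)\prod_ex(u_e)^{n_e}.
\end{equation}
Here $u$ runs over the nowhere-zero $A$-valued flows on the prism, and $w(u)$ is
the contraction of the structure tensors of $\fg$ with $\fg_{u_e}$ on the edge
$e$.

Such a flow is determined by its values $a_1,a_2,a_3$ on the rungs, whose sum is
zero, and by its values $y,y'$ on one edge of each triangle. The first triangle
contributes the trilinear form
$$
\operatorname{tr}\big(\ad X_3\,\ad X_2\,\ad X_1\,\big|\,\fg_y\big),
\qquad X_i\in\fg_{a_i}.
$$
The space $\fg_y$ is the kernel of the divergence $k^3\to k$. So this trace is the
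trace on $k^3$, computed from \eqref{E:bracket}, minus the trace on $k$, computed
from \eqref{E:div}. It is thus given by a homogeneous cubic polynomial in
$y,a_1,a_2$, whose part of degree three in $y$ is
$$(3-1)\prod_{i=1}^3(X_i\cdot y).$$
The same holds for the second triangle, with $y'$ in place of $y$.

Contract the two forms using \eqref{E:propagator}. We find that $w$ is given by a
homogeneous polynomial of degree nine in $a_1,a_2,y,y'$. Its part of degree six in
$(y,y')$ is
$$\pm4\prod_{i=1}^3\det(a_i,y,y').$$
This polynomial is nonzero because $p$ is odd. Its product with the first
coordinates of the nine edge values is a nonzero polynomial of degree $18<q$, so
it does not vanish identically on $A^4$. Hence $w(u)\neq0$ for some nowhere-zero
flow $u$.

The functions $x(u_e)$ separate flows, so the monomials in them span all
$k$-valued functions on this finite set. Therefore \eqref{E:sum} is nonzero for
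some choice of the $n_e$. As $w(-u)=-w(u)$, the corresponding $\ell$ is odd.
Adding a multiple of the even number $q^3-1$ to one $n_e$ does not change the sum.
So we obtain such graphs for infinitely many odd $\ell$.

By \eqref{E:test}, the element $C(\Gamma)-rC(\Gamma)$ is then nonzero in
$\Afr\otimes\BF_p$. By Lemma~\ref{L:connected} it is fixed by $\pi$, which factors
through $\Qfr$. Its class in $\Qfr_{\ell+3}\otimes\BF_p=Q_{\ell+3}\otimes\BF_p$ is
therefore nonzero.
\end{proof}

\section{Proof of the main theorems}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:modp}]
Assume (ii). The kernel of $\phi$ is torsion by Kontsevich's theorem, so
$\phi\otimes\BZ_{(p)}$ is an isomorphism between modules that are free of finite
rank in each degree. The filtration of $(\calK/\calK_{n+1})\otimes\BZ_{(p)}$
therefore splits, and every homomorphism defined on its last term extends. This
gives (iii), which contains (i).

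Now assume (i), and suppose that (ii) fails. There is then a torsion index $a$.
Put $N=q_am_a$ and consider the ring homomorphism
$$
\psi\colon\BF_p[y_i]/(\text{degree}>N)\longrightarrow\hK/(p\hK+\hK_{N+1}),
\qquad y_i\longmapsto g_i-1.
$$

We claim that $\psi$ is injective. Let $f\neq0$ have lowest homogeneous part
$f_n$. By \eqref{E:poly}, some weight system $w\colon\calA_n\to\BF_p$ satisfies
$w(f_n)\neq0$. An invariant integrating $w$ defines a linear function on the
target of $\psi$, and its value on $\psi(f)$ is $w(f_n)$. This proves the claim.

Consequently \eqref{E:relation} gives
$$
(1+y_a)^{q_a}=\prod_{m_i>m_a}(1+y_i)^{c_{ai}}
$$
in $\BF_p[y_i]$ modulo terms of degree greater than $N$. The monomial
$y_a^{q_a}$ has degree $N$. It occurs on the left and not on the right, which is a
contradiction.
\end{proof}

The proof shows that a cyclic summand of order $q=p^k$ in $Q_m$ forces a
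nonintegrable weight system modulo $p$ of degree at most $qm$.

\begin{proof}[Proof of Theorem~\ref{T:integral}]
If $\fk_p$ is generated by $h$ elements, then Propositions~\ref{P:relations}
and~\ref{P:rank} give $\tau_p\leq h+1$.

If $\tau_p\geq2$, then the homogeneous ideal $\fk_p$ is nonzero in some degree
$n$. The groups $Q_2$ and $Q_3$ have rank one \cite{BN}, so the polynomial ring
\eqref{E:poly} has variables of degrees $2$ and $3$. Multiplying by them shows
that $\fk_p$ is nonzero in every degree at least $n+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dichotomy}]
Suppose that (A) fails. Reversal then acts trivially on each
$(\calK/\calK_{n+1})\otimes\BQ$. By Kontsevich's theorem it acts trivially on
$\calA\otimes\BQ$, and hence on $Q\otimes\BQ$.

Let $p$ be odd. The $(-1)$-eigenspace of $r$ on $Q_n\otimes\BZ_{(p)}$ is a direct
summand, and we have just seen that it is finite. By Proposition~\ref{P:odd} it is
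nonzero for infinitely many $n$. So $\tau_p=\infty$. By
Theorem~\ref{T:integral}, the ideal $\fk_p$ is not finitely generated and is
nonzero in all large degrees.

In such a degree, choose a linear function on $\calA_n\otimes\BF_p$ that does not
vanish on $\fk_p$. It is a weight system that is nonzero on $\ker\phi$, so it is
not integrable in any group containing $\BF_p$. This is (B).
\end{proof}

\end{document}
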